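# Scalar curvature controls Riemann curvature in $L^p$ for $1<p\le 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang and Naber proved that noncollapsed manifolds with two-sided Ricci bounds have Riemann curvature bounded in $L^2$. We remove the upper Ricci bound and weaken the lower bound to an integral one. For $1<p\le2$, the $L^p$ norm of the Riemann tensor is controlled by that of the scalar curvature. The estimate is false for $p>2$.

## 1. Introduction

Let $(M^n,g)$ be complete, with $n\ge4$. Write $S$ for the scalar curvature, $S_+$ for its positive part, and $\mathrm{Ric}_-\ge0$ for the negative part of the lowest Ricci eigenvalue. To my knowledge, the best previous estimates in general dimension are the following.

* If $|\mathrm{Ric}|\le n-1$ and $\operatorname{Vol}B_1(o)\ge \mathrm v$, then $\int_{B_1(o)}|\mathrm{Rm}|^p\le C$. This is due to Cheeger–Naber [CN] for $p<2$ and to Jiang–Naber [JN] for $p=2$.
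* Huang–Zhang [HZ] prove the $L^2$ bound under uniform noncollapsing and a two-sided bound $\int|\mathrm{Ric}|^q\le\Lambda$ with $q>n/2$. They need a further hypothesis, which postulates codimension four regularity and pointwise estimates for $\mathrm{Rm}$, $\nabla \mathrm{Rm}$ and two derivatives of $\mathrm{Ric}$ on almost Euclidean balls.

**Theorem 1.** *Let $q>n/2$ and $1<p\le2$. Suppose that*
$$\operatorname{Vol}B_r(x)\ge \mathrm v r^n\quad(x\in B_3(o),\ r\le1),\qquad \int_{B_4(o)}\mathrm{Ric}_-^q\le\Lambda. \tag{H}$$
*Then, with $C=C(n,p,q,\mathrm v,\Lambda)$,*
$$\int_{B_1(o)}|\mathrm{Rm}|^p\le C\Big(1+\int_{B_2(o)}S_+^p\Big). \tag{1.1}$$
*Moreover, for every $\varepsilon>0$ and $r\le1$,*
$$\operatorname{Vol}\{x\in B_1(o):\operatorname{Vol}B_r(x)\le(1-\varepsilon)\omega_nr^n\}\le C_\varepsilon r^{2p}\Big(1+\int_{B_2(o)}S_+^p\Big). \tag{1.2}$$

**Corollary 2.** *If $\mathrm{Ric}\ge-(n-1)$ and $\operatorname{Vol}B_1(o)\ge\mathrm v$, then*
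$$\int_{B_1(o)}|\mathrm{Rm}|^2\le C(n,\mathrm v)\Big(1+\int_{B_2(o)}S^2\Big).$$

Theorem 1 contains the curvature estimates of [CN] and [JN], and removes the extra hypothesis of [HZ]. It also lowers the integrability required of the positive part of the Ricci tensor from $q>n/2$ to $2$, in every dimension. This is optimal, since $|S|\le C|\mathrm{Rm}|$: under (H), an $L^p$ bound on $\mathrm{Rm}$ is *equivalent* to one on $S$, up to shrinking the ball.

Jiang–Wei [JW] proved diffeomorphism finiteness for closed manifolds with Ricci curvature and volume bounded below, and diameter and $\int|\mathrm{Rm}|^{n/2}$ bounded above. For Kähler surfaces they replace the last bound by one on $\int S^2$. Corollary 2 and a covering remove the Kähler assumption.

**Corollary 3.** *Closed $4$-manifolds with $\mathrm{Ric}\ge-3$, $\operatorname{Vol}\ge\mathrm v$, $\operatorname{diam}\le D$ and $\int S^2\le\Lambda$ have finitely many diffeomorphism types.*

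Rescaled Eguchi–Hanson metrics times $\mathbb R^{n-4}$ show that (1.1) fails for $p>2$. For examples outside the scope of the earlier results, multiply
$$dt^2+\big((1-\epsilon)t+\epsilon\lambda\tanh(t/\lambda)\big)^2g_{S^3},\qquad \epsilon^2\log(1/\lambda)=1,\quad\lambda\to0,$$
by $\mathbb R^{n-4}$. These metrics are noncollapsed, with $\mathrm{Ric}\ge0$ and $S\asymp\epsilon(t+\lambda)^{-2}$. So $S$ is locally bounded in $L^2$, but in no $L^s$ with $s>2$.

**Method.** Our hypotheses give no bound on the harmonic radius, even on almost Euclidean balls. Section 3 instead treats the metric in harmonic coordinates as a map into $GL_n/O_n$ and proves a Calderón–Zygmund estimate for that map. Section 4 adapts the slicing argument of [CN]. Sections 5 and 6 prove a packing estimate, following the nondegeneracy strategy of [JN] and [CJN]. Section 7 reaches $p=2$ by linearizing the curvature on necks and using a refined Kato inequality, which is also used on necks in [HZ]. The curvature estimates quoted above are not used in the proof.

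## 2. Background

Assume (H) throughout, and put $k=n-4$ and $\gamma=1-n/(2q)$. Constants $c,C$ depend on $n,p,q,\mathrm v,\Lambda$. Apart from the fixed balls about $o$, balls are centred in $B_3(o)$ and have uniformly small radius before any rescaling. We write $\langle f\rangle_A$ for the average of $f$ on $A$, and $G_u=(\langle\nabla u^a,\nabla u^b\rangle)$ for the Gram matrix of a map $u$.

### 2.1. Analytic tools

By Petersen–Wei [PW], $\operatorname{Vol}B_r\le Cr^n$, and $\psi=(\Delta d_x-(n-1)/d_x)_+$ satisfies $\int_{B_1(x)}\psi^{2q}\le C$. By Yang [Y, §7], the Euclidean Sobolev inequality holds uniformly for functions supported in small balls.

The following local version of a construction in [CMT] makes the theory of lower Ricci bounds available. By [CMT, Lemma 2.2], the weighted manifold $(e^{2f}g,e^{2f}dV)$, whose Laplacian is $e^{-2f}\Delta$, has $N$-Bakry–Émery curvature at least
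$$e^{-2f}\big(-\mathrm{Ric}_--\Delta f-c_N|\nabla f|^2\big),\qquad c_N=\frac{(n-2)(N-2)}{N-n}.$$
For small $R$, put $\lambda=R^{-\gamma}$ and choose $N$ with $c_N=\lambda/2$. Since $R^{2\gamma}\|\lambda\,\mathrm{Ric}_-\|_{L^q}$ is small, Moser iteration and a Neumann series give a solution $1\le\varphi\le2$ of $\Delta\varphi+\lambda\,\mathrm{Ric}_-\varphi=0$ on $B_R(x)$.

For $f=f_0:=\lambda^{-1}\log\varphi$, the curvature is nonnegative. So the Cheeger–Colding construction gives a cutoff $\chi$ compactly supported in $B_R$, equal to $1$ on $B_{cR}$, with $R|\nabla\chi|+R^2|\Delta\chi|\le C$. For $f=f_0-\log\chi$, the component of $\{\chi>0\}$ containing $x$ is complete and has curvature at least $-C\lambda R^{-2}$.

Thus $B_{cR}(x)$ agrees, up to the factor $e^{2f_0}$, with part of an $\mathrm{RCD}(-C\lambda R^{-2},N)$ space having the same harmonic functions. As $R\to0$, we have $f_0\to0$ and $N\to n$. The following standard facts therefore hold; see [MN, J].

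**(A1)** The Neumann–Poincaré inequalities in $L^t$, $1\le t\le2$, hold on balls. There are cutoffs $\phi$ equal to $1$ on $B_r$, supported in $B_{2r}$, with $r|\nabla\phi|+r^2|\Delta\phi|\le C$.

**(A2)** If $\Delta f=a$ is constant on $B_{2r}$, then $\sup_{B_r}|\nabla f|\le C(r^{-1}\langle|f|\rangle_{B_{2r}}+r|a|)$. Dirichlet Green functions are at most $Cd^{2-n}$.

**(A3)** For $f\in W^{1,2}_0(B_r)$ and $1\le t\le2$, we have $r^{-1}\|f\|_t+\|\nabla f\|_t\le Cr\|\Delta f\|_t$. For $t=1$, $\Delta f$ may be a measure. This case is Stampacchia's estimate, dual to the $L^\infty$ bound for solutions of $\Delta\varphi=\operatorname{div}Y$ with $Y$ bounded.

**(A4)** Put $\mathrm{Ric}^+=\mathrm{Ric}+\mathrm{Ric}_-\,g\ge0$ and
$$\mathcal B_r(f)=r^2\big\langle|\nabla^2f|^2+\mathrm{Ric}^+(\nabla f,\nabla f)\big\rangle_{B_r}.$$
This is a nonnegative quadratic form; for maps we sum over components. For harmonic $f$ and any constant $a$, Bochner's formula and (A1) give
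$$\mathcal B_r(f)\le C\big\langle\big||\nabla f|^2-a\big|\big\rangle_{B_{2r}}+Cr^{2\gamma}\sup_{B_{2r}}|\nabla f|^2 .$$

The next inequality is known under pointwise lower Ricci bounds (Cao–Cheng–Thalmaier).

**Lemma 2.1.** *For smooth $f$, $\ \|\nabla^2f\|_{L^p(B_r)}\le C\big\||\Delta f|+r^{-1}|\nabla f|\big\|_{L^p(B_{2r})}$.*

*Proof.* Let $\mathcal G$ be the Dirichlet Green operator of $B_{20r}$. Consider $b\mapsto\nabla^2\mathcal Gb|_{B_{2r}}$ for $b$ supported in $B_{2r}$. This operator is bounded on $L^2$ by Bochner's formula with a cutoff. The $\mathrm{Ric}_-$ term is absorbed by the Sobolev inequality, since $\|\mathrm{Ric}_-\|_{L^{n/2}(B_{20r})}\le Cr^{2\gamma}$.

Suppose $b$ has mean zero and support in $B_s(y)$. Applying (A2) in both variables gives $|\nabla\mathcal Gb|\le Cst^{-n}\|b\|_1$ at points of $B_{5r}$ at distance $t\ge8s$ from $y$. By (A4) and summation over dyadic annuli,
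$$\int_{B_{2r}\setminus B_{20s}(y)}|\nabla^2\mathcal Gb|\le C\|b\|_1.$$
The Calderón–Zygmund decomposition gives weak type $(1,1)$, hence boundedness on $L^p$. Apply this to $b=\Delta\big(\phi(f-\langle f\rangle_{B_{2r}})\big)$. ∎

**Lemma 2.2** (absorption, after L. Simon). *There is $\varepsilon_*>0$ with the following property. Let $\mathfrak m$ be a finite measure on $B_{2r}(x)$. Suppose that*
$$\mathfrak m(B_s(y))\le\varepsilon_*\mathfrak m(B_{4s}(y))+K(r/s)^4\quad\text{whenever }10s\le2r-d(x,y).$$
*Then $\mathfrak m(B_r(x))\le CK$.*

*Proof.* Let $A$ be the supremum of $s^4\mathfrak m(B_s(y))$ over these balls. Each $B_{4s}(y)$ is covered by $C$ such balls of radius $s/2$. Hence $A\le C\varepsilon_*A+Kr^4$. ∎

### 2.2. A monotone quantity

Consider the signed measure $\nu_x=2n\,dV-\Delta d_x^2$. Its negative part is at most $2d_x\psi\,dV$, so $\nu_x^-(B_s(x))\le Cs^{n+\gamma}$. For smooth $f$ and almost every $s$, integration by parts gives
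$$\frac d{ds}\Big(s^{-n}\int_{B_s(x)}f\Big)=\frac1{2s^{n+1}}\Big(\int_{B_s(x)}(s^2-d_x^2)\Delta f-\int_{B_s(x)}f\,d\nu_x\Big). \tag{2.1}$$
Define
$$\mathcal V(x,r)=\frac{\operatorname{Vol}B_r(x)}{\omega_nr^n},\qquad \Phi(x,r)=r^\gamma+\frac1{2\omega_n}\int_0^r|\nu_x|(B_s(x))\frac{ds}{s^{n+1}} .$$
The function $\Phi$ is increasing in $r$. Taking $f=1$ in (2.1) gives
$$|\Phi(x,r)-(1-\mathcal V(x,r))|\le Cr^\gamma. \tag{2.2}$$
The defect $\mathcal E(x,s)=\Phi(x,40s)-\Phi(x,20s)$ satisfies
$$s^{-n}|\nu_x|(B_{20s}(x))+s^\gamma\le C\mathcal E(x,s). \tag{2.3}$$

### 2.3. Blow-ups

A *blow-up sequence* is a sequence $(M_j,r_j^{-2}g_j,x_j)$, where each $(M_j,g_j,o_j)$ satisfies (H), $r_j\to0$, and $\limsup d(x_j,o_j)\le2$. After rescaling, $\Phi$, $\mathcal E$ and the errors $r^\gamma$ keep their unscaled values. We pass to subsequences freely and often omit $j$. Convergence in $L^t$ to a continuous function is understood through Gromov–Hausdorff approximations.

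Apply §2.1 with $R=r_j^{1/2}$. The RCD versions of Cheeger–Colding theory [DG, BGHZ, AH, ABS] give the following.

**(B1)** The sequence subconverges to an $\mathrm{RCD}(0,n)$ space $X$, and volume converges to $\mathcal H^n$. If $\mathcal V(y,r)=1$ in $X$, then $B_{r/2}(y)$ is Euclidean. If $\mathcal V(y,\cdot)$ is constant, then $X$ is a metric cone with vertex $y$. Tangent cones are metric cones. Each such cone can be written as $\mathbb R^l\times C(Z)$ with vertex set exactly $\mathbb R^l\times\{\text{tip}\}$.

**(B2)** Locally uniformly bounded harmonic functions subconverge locally uniformly to harmonic functions, and their Gram matrices converge in $L^1_{loc}$. Every harmonic function on a ball of $X$ is such a limit on smaller balls.

**(B3)** Let $v_j$ be harmonic $\mathbb R^l$-valued maps on balls of radii tending to infinity, with $v_j(x_j)=0$ and $G_{v_j}\to I$ in $L^1_{loc}$. Then $X=\mathbb R^l\times Y$, and $v_j$ subconverges to the projection.

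Here is a check of the normalization in (B1). By [BGHZ] the limit measure is $a\mathcal H^n$, and $0<a\le1$ by (H) and (2.2). Blow up at a regular point and take harmonic maps $u_j$ converging to the coordinates. Integration by parts shows that the density of $(u_j)_*(\det G_{u_j}\,dV)$ has local variation $O(\int|\nabla^2u_j|)\to0$. So this density tends to $a$ in $L^1_{loc}$. By the area formula it is $L^1$-close to the integer-valued multiplicity of $u_j$. Hence $a=1$.

## 3. Almost Euclidean balls

The *distortion* of a map $v$ is $\sup\big||v(y)-v(z)|-d(y,z)\big|$. The next lemma is a version of the canonical Reifenberg theorem of [CJN].

**Lemma 3.1.** *For every small $\varepsilon>0$ there is $\delta>0$ with the following property. If $\Phi(\cdot,100r)\le\delta$ on $B_{100r}(x)$, there is a harmonic map $u:B_{30r}(x)\to\mathbb R^n$ with $u(x)=0$, called an $\varepsilon$-chart. After rescaling to $r=1$, it satisfies:*

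*(a) For $y\in B_4(x)$ and $s\le4$ there is $T\in GL_n$, with $T=I$ if $s=4$, such that $v=Tu$ has distortion at most $\varepsilon s$ on $B_s(y)$ and*
$$\big\langle|G_v-I|+s^2|\nabla^2v|^2\big\rangle_{B_s(y)}\le\varepsilon .$$

*(b) On $B_3(x)$, $\ c\,d(y,z)^{3/2}\le|u(y)-u(z)|\le Cd(y,z)$. In particular, $u$ is a diffeomorphism of $B_3(x)$ onto its image.*

*Proof.* As $\delta\to0$, all balls $B_{40s}(y)$ with $y\in B_4(x)$ and $s\le1$ become uniformly close to Euclidean balls after rescaling. Fix $\varepsilon'\ll\varepsilon$. By (B2), choose a harmonic $u$ with distortion at most $\varepsilon'$.

On a Euclidean ball $B_s$, a harmonic map $v$ of distortion at most $\varepsilon's$ is within $C\varepsilon's$ of a rigid motion. Interior estimates give $|G_v-I|\le C\varepsilon'$ on $B_{s/2}$. They also give $T$, with $|T-I|\le C\varepsilon'$, such that $Tv$ has distortion at most $C\varepsilon'\theta^2s$ on $B_{\theta s}$. Fix $\theta$ with $C\theta<1/2$.

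By (B2), for small $\delta$ the same conclusions hold on $M$ with doubled constants, the first in the $L^1$ mean. So we may iterate from $s=16$. With (A4) this proves (a), and the resulting matrices satisfy $|T|\le Cs^{-C\varepsilon'}\le Cs^{-1/2}$. Taking $s\asymp d(y,z)$ gives the lower bound in (b), and (A2) gives the upper bound. Since $u$ is smooth and $3/2<2$, the lower bound forces $du$ to be injective. ∎

Regard $G=G_u$ as a map into the symmetric space $\mathcal P$ of positive definite matrices, with metric $|\dot G|^2=\operatorname{tr}(G^{-1}\dot GG^{-1}\dot G)$. Put $h=|dG|$. Both $h$ and the norm of the covariant Hessian $\nabla dG$ are unchanged when $u$ is replaced by $Tu$. So pointwise inequalities can be checked assuming $G=I$ at the point. We have
$$2\nabla^2u^a(\nabla u^b,\nabla u^c)=\langle\nabla G^{ab},\nabla u^c\rangle+\langle\nabla G^{ac},\nabla u^b\rangle-\langle\nabla G^{bc},\nabla u^a\rangle,$$
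$$\Delta G^{ab}=2\langle\nabla^2u^a,\nabla^2u^b\rangle+2\,\mathrm{Ric}(\nabla u^a,\nabla u^b). \tag{3.1}$$
Where $G=I$, the first identity and its derivative give $|\nabla^2u|\asymp h$ and $|\nabla^3u|\le C(|\nabla dG|+h^2)$. The Ricci identity and (3.1) now give, at every point,
$$|\mathrm{Rm}|\le C(|\nabla dG|+h^2),\qquad|\operatorname{tr}\nabla dG|\le C(|\mathrm{Ric}|+h^2). \tag{3.2}$$
Since $G\le C$, we also have $|\nabla^2u|\le Ch$ everywhere.

**Proposition 3.2.** *There are $\varepsilon_0,\theta>0$ such that, for an $\varepsilon_0$-chart at scale $1$ and every $B_{2s}(y)\subset B_2(x)$ with $s\le1$,*
$$\big\||\nabla dG|+h^2\big\|_{L^p(B_s(y))}\le C\big\||\mathrm{Ric}|+s^{-2}\big\|_{L^p(B_{2s}(y))}, \tag{3.3}$$
$$\langle h^p\rangle_{B_{\theta s}(y)}^{1/p}\le\theta^{-1/2}\langle h^p\rangle^{1/p}_{B_s(y)}+Cs\langle|\mathrm{Ric}|^p\rangle^{1/p}_{B_s(y)} . \tag{3.4}$$

*Proof.* Take an $\varepsilon$-chart, and put $\sigma=C\sqrt\varepsilon$ and $m_s=\min(h/s,s^{-2})$. By Lemma 3.1(a), $h\le\sigma/s$ on at least half of every ball of radius $s$.

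For $t=2^i\sigma/s$, $i\ge0$, cover $B_s$ with bounded overlap by balls of radius $\sigma/t$. The function $\min((h-t)_+,t)$ vanishes on half of each of them. The Poincaré inequality gives
$$t^{2p}\operatorname{Vol}(B_s\cap\{h>2t\})\le C\sigma^p\int_{B_{2s}\cap\{t<h<2t\}}|\nabla h|^p .$$
Sum over $t$, using $|\nabla h|\le|\nabla dG|$. Where $h\le2\sigma/s$, we have $h^2\le2\sigma m_s$. Hence
$$\sigma^{-1}\|h^2\|_{L^p(B_s)}\le C\big\||\nabla dG|+m_s\big\|_{L^p(B_{2s})}. \tag{3.5}$$

Choose a maximal $1$-separated subset of $\mathcal P$. At each of its points, multiply the normal coordinate functions by a fixed radial cutoff equal to $1$ on the ball of radius $2$. Since $\mathcal P$ is homogeneous, the resulting functions $\psi_\alpha$ satisfy
$$\sum_\alpha|d\psi_\alpha(\xi)|^p\asymp|\xi|^p,\qquad \sum_\alpha|\nabla^2\psi_\alpha|^p\le C.$$
Put $f_\alpha=\psi_\alpha\circ G$. The chain rule and (3.2) give
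$$\sum|\nabla f_\alpha|^p\asymp h^p,\qquad\sum|\Delta f_\alpha|^p\le C(|\mathrm{Ric}|+h^2)^p,\qquad|\nabla dG|^p\le C\sum|\nabla^2f_\alpha|^p+Ch^{2p}.$$
Apply Lemma 2.1 to each $f_\alpha$ and sum the $p$-th powers. Since $h/s\le h^2+m_s$,
$$\|\nabla dG\|_{L^p(B_{2s})}\le C\big\||\mathrm{Ric}|+h^2+m_s\big\|_{L^p(B_{4s})}. \tag{3.6}$$

By (3.5) and (3.6), the finite measure $\mathfrak m=(|\nabla dG|^p+\sigma^{-p}h^{2p})\,dV$ satisfies
$$\mathfrak m(B_s)\le C\sigma^p\mathfrak m(B_{4s})+C\int_{B_{4s}}(|\mathrm{Ric}|+m_s)^p.$$
Also $m_{s'}\le(s/s')^2m_s$ for $s'\le s$. For small $\sigma$, Lemma 2.2 therefore gives
$$\big\||\nabla dG|+\sigma^{-1}h^2\big\|_{L^p(B_s)}\le C\big\||\mathrm{Ric}|+m_s\big\|_{L^p(B_{2s})}, \tag{3.7}$$
with $C$ independent of $\sigma$. This proves (3.3).

Let $f_\alpha'$ be the harmonic replacement of $f_\alpha$ on $B_{s/2}$. By (A3) and (3.7),
$$\sum\|\nabla(f_\alpha-f'_\alpha)\|^p_{L^p(B_{s/2})}\le C\big\|s|\mathrm{Ric}|+\sigma h\big\|^p_{L^p(B_s)}.$$
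By (A1) and (A2), $\sup_{B_{s/4}}|\nabla f'_\alpha|^p\le C\langle|\nabla f'_\alpha|^p\rangle_{B_{s/2}}$. Summing gives (3.4) with $C+C_\theta\sigma$ in place of $\theta^{-1/2}$. Choose $\theta$, and then $\varepsilon_0$, small. ∎

Fix a small $\varepsilon_1<1/2$, at most the $\delta$ that Lemma 3.1 assigns to $\varepsilon_0$. Define
$$\rho(x)=\sup\{r:\Phi(\cdot,r)\le\varepsilon_1\text{ on }B_r(x)\}.$$
This function is positive, $1$-Lipschitz, and at most $\varepsilon_1^{1/\gamma}$. By (3.2) and (3.3),
$$\int_{B_s(y)}|\mathrm{Rm}|^p\le Cs^{n-2p}+C\int_{B_{2s}(y)}|\mathrm{Ric}|^p\qquad\text{if }100s<\rho(y). \tag{3.8}$$
A Whitney covering gives, for measurable $A$,
$$\int_A|\mathrm{Rm}|^p\le C\int_{A^*}(\rho^{-2p}+|\mathrm{Ric}|^p),\qquad A^*=\bigcup_{y\in A}B_{\rho(y)/10}(y). \tag{3.9}$$

In a blow-up sequence we rescale $\rho$ as a length. It subconverges to a function $\rho_\infty:X\to[0,\infty]$. By (2.2), $\rho_\infty$ is positive at points with a Euclidean tangent cone, and is infinite if $X=\mathbb R^n$.

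Our model spaces are $X_\Gamma=\mathbb R^k\times(\mathbb R^4/\Gamma)$, where $\Gamma\subset O(4)$ acts freely on $S^3$ and $1<|\Gamma|\le\omega_n/\mathrm v$. There are finitely many up to isometry. Let $\zeta$ be the distance to the *axis* $\mathbb R^k\times\{0\}$. The density on the axis is at most $1/2$, and balls $B_{c\zeta(y)}(y)$ are Euclidean. So whenever $X=X_\Gamma$,
$$c_0\zeta\le\rho_\infty\le\zeta \tag{3.10}$$
for a fixed $c_0>0$.

## 4. Limits without Ricci curvature

Put $\Xi=|\mathrm{Ric}|+\rho^{2p-2}|\mathrm{Ric}|^p$, which scales like curvature. Call a blow-up sequence, and its limit, *Ricci-null* if $\int_{B_R(x_j)}\Xi\to0$ for every $R$. By a diagonal argument, tangent cones of Ricci-null limits are Ricci-null limits.

**Proposition 4.1.** *In a Ricci-null limit, $\mathcal R=\{\rho_\infty>0\}$ is a smooth Ricci-flat manifold. In particular, $\mathcal R$ is exactly the set of points with a Euclidean tangent cone.*

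*Proof.* Near a point of $\mathcal R$, rescale so that there are $\varepsilon_0$-charts $u_j$ at scale $1$ and $\int_{B_2}|\mathrm{Ric}|^p\to0$. By Lemma 3.1(b), the charts subconverge to a topological chart $u$. By (3.3), $h^2$ and $\nabla dG$ are bounded in $L^p(B_1)$. Iterating (3.4) gives
$$\limsup_j\sup_{y\in B_{1/2}}\langle h\rangle_{B_s(y)}\le Cs^{-1/2}\qquad(s\le1/2).$$
The functions $G^{ab}$ and $\log\det G$ have gradients at most $Ch$, and are bounded on half of $B_1$. By the Poincaré inequality and Campanato's argument, they subconverge in $L^1_{loc}(B_{1/2})$ to Hölder functions. Thus $G_j\to G$, where $G$ is continuous and positive definite.

Apply (B3) to blow-ups of $G(y)^{-1/2}u_j$ at points tending to $y$. It shows that
$$|G(y)^{-1/2}(u(z)-u(z'))|/d(z,z')\to1\qquad\text{as }z,z'\to y.$$
So in the chart $u$, the length metric of $X$ is that of the Riemannian metric $G^{-1}$.

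Now work in the coordinates $z=u_j$ on $U=B_{1/4}(0)\subset\mathbb R^n$. There $dV=J\,dz$ with $J=(\det G_j)^{-1/2}\ge c$, and $|\partial f|\le CJ|\nabla f|$ because $G_j\le C$. The functions
$$G_j^{cd}\partial_dG_j^{ab}=\langle\nabla G_j^{ab},\nabla u_j^c\rangle$$
are bounded by $Ch$, and their gradients by $C(|\nabla dG|+h^2)$. So they are bounded in $W^{1,1}(U)$, and $\partial G_j$ subconverges almost everywhere.

The functions $J(1+h^2)$ are uniformly integrable on $U$, because $h^2$ is bounded in $L^p(dV)$ and $G_j\to G$ in $dV$-measure. We may therefore pass to the limit in the weak forms of $\Delta u_j=0$ and (3.1), and the Ricci term disappears. Thus $G$ is a continuous $W^{1,2}$ solution of a uniformly elliptic diagonal system whose right side is quadratic in $\partial G$. Such solutions are smooth [G, Ch. VI]. Bochner's formula for the limit metric then gives $\mathrm{Ric}=0$. ∎

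**Proposition 4.2.** *If $Z$ is a circle of length less than $2\pi$, then $\mathbb R^{n-2}\times C(Z)$ is not a Ricci-null limit.*

*Proof.* Suppose it is, with base point a vertex. Put $l=n-2$, and take harmonic maps $u=u_j:B_{20}\to\mathbb R^l$ converging to the projection. Then $G_u\to I$ in $L^1_{loc}$ and $\nabla^2u\to0$ in $L^2_{loc}$. Put
$$\omega^a=du^1\wedge\dots\wedge du^a,\qquad K^a=|\omega^a|^{-3}\big(|\omega^a|^2|\nabla\omega^a|^2-|\langle\nabla\omega^a,\omega^a\rangle|^2\big),$$
with $K^a=0$ where $\omega^a=0$. The rough Laplacian of $\omega^a$ is bounded by $C(|\mathrm{Ric}|+|\nabla^2u|^2)$. Regularizing $|\omega^a|$ by $(|\omega^a|^2+t)^{1/2}$ gives, distributionally,
$$K^a\le\Delta(|\omega^a|-1)+C(|\mathrm{Ric}|+|\nabla^2u|^2).$$
Test with a cutoff. It follows that $e=\Xi+\sum_aK^a$ satisfies $\int_{B_5}e\le\eta_j^2$ for some positive $\eta_j\to0$.

*Step 1: choosing a slice.* For $y\in\bar B_1$ and dyadic $s\le1$, let $T(y,s)$ be the lower triangular matrix with positive diagonal such that $\langle G_{Tu}\rangle_{B_s(y)}=I$, if it exists. Its diagonal entries are at least $c$, because $G_u\le C$.

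Call $(y,s)$ *split* if $\langle|G_{Tu}-I|\rangle_{B_s(y)}\le\tau$. Call it *admissible* if $(y,s')$ is split for all dyadic $s'\in(s,1]$. For fixed $s$ and large $j$, every $(y,s)$ is split. For admissible $(y,s)$ with $s<1$, the matrix exists and $|T(y,s)T(y,2s)^{-1}-I|\le C\tau$. Using (A2), fix $\tau$ so small that this implies
$$|\nabla(T(y,s)u)|\le CR^{1/4}\quad\text{on }B_{Rs}(y),\qquad1\le R\le1/(2s). \tag{4.1}$$

Call an admissible $(y,s)$ with $s\le1/16$ *heavy* if $\det T(y,s)\int_{B_s(y)}e>\eta_js^l$. In that case (4.1) gives
$$|u(B_{5s}(y))|\le\frac{Cs^l}{\det T(y,s)}\le\frac C{\eta_j}\int_{B_s(y)}e .$$
By the Vitali lemma, the union of the heavy balls has image of measure at most $C\eta_j$. Choose $z_j\to0$ outside this image, and put $\Sigma_j=u^{-1}(z_j)\cap\bar B_1$.

*Step 2: blow-ups along the slice split.* Let $(y_j,s_j)$ be admissible, with $y_j\in\Sigma_j$ and $s_j\to0$. Rescale $s_j$ to $1$, and put $v=T(y_j,s_j)(u-z_j)/s_j$. No ball centred at $y_j$ is heavy. Passing from $u$ to $Tu$ multiplies $K^a$ by the product of the first $a$ diagonal entries of $T$, which is at most $C\det T$. So the new sequence is Ricci-null, and the quantities $K^a$ formed from $v$ tend to $0$ in $L^1_{loc}$. By (4.1) and (A4), $\nabla^2v$ is bounded in $L^2_{loc}$.

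We show by induction on $a$ that $\nabla^2v^a\to0$ in $L^2_{loc}$. For $b<a$, the induction hypothesis and (3.1) give $\Delta G_v^{ab}\to0$ in $L^1_{loc}$. By (A3), $G^{ab}_v$ differs from its harmonic replacement on $B_R$ by $o(1)$ in $W^{1,1}$. By (4.1) and (A2), that replacement has gradient at most $CR^{-1/2}$ on $B_{R/2}$. Letting $R\to\infty$ gives $\nabla G_v^{ab}\to0$ in $L^1_{loc}$.

Consequently, for $b,c<a$, we have locally in measure
$$G_v^{bc}\to\delta^{bc},\qquad G_v^{ab}\to0,\qquad\nabla^2v^a(\nabla v^b,\cdot)\to0.$$
So $|\omega^a|^3K^a$ differs by $o(1)$, in measure, from
$$|\nabla v^a|^2|\nabla^2v^a|^2-|\nabla^2v^a(\nabla v^a,\cdot)|^2\ \ge\ \tfrac1n|\nabla v^a|^2|\nabla^2v^a|^2 .$$
The inequality holds because $\nabla^2v^a$ is trace-free. Hence $\nabla G_v^{aa}\to0$ in measure, and so in $L^1_{loc}$. Thus $G_v^{aa}\to1$, and (A4) completes the induction.

We conclude that $G_v\to I$ in $L^1_{loc}$. Applying this to a largest non-split scale shows that, for large $j$, every $(y,s)$ with $y\in\Sigma_j$ is split.

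*Step 3: the contradiction.* Suppose continuous maps $v_j$ converge to the projection of a Ricci-null limit $\mathbb R^l\times Y$. Then every point $(0,y)\in\mathcal R$ is a limit of zeros of $v_j$. To see this, transfer a small disc $D^l\times\{y\}$ to $M_j$ using the charts, and apply Brouwer degree.

So every nonvertex point of $\{0\}\times C(Z)$ in $B_1$ is a limit of points of $\Sigma_j$. If $y_j$ minimizes $\rho$ on $\Sigma_j$, it follows that $\rho(y_j)\to0$ and that $y_j$ tends to the base point. Blow up at $y_j$, at a dyadic scale in $(\rho(y_j)/2,\rho(y_j)]$. By Step 2 and (B3), we obtain a Ricci-null limit $\mathbb R^l\times Y$ with $1\le\rho_\infty\le2$ at the base point.

By minimality, $\rho_\infty\ge1$ on $\mathcal R\cap(\{0\}\times Y)$. Since $Y$ is connected and $\rho_\infty$ is continuous, the whole limit is smooth. It is Ricci-flat and $\dim Y=2$, so it is flat. It has Euclidean volume growth, so it is $\mathbb R^n$. Then $\rho_\infty=\infty$, a contradiction. ∎

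**Proposition 4.3.** *A Ricci-null limit $X=\mathbb R^l\times C(Z)$ with $l\ge n-4$ is $\mathbb R^n$ or some $X_\Gamma$.*

*Proof.* Use downward induction on $l$. Tangent cones away from $\mathbb R^l\times\{\text{tip}\}$ split off $\mathbb R^{l+1}$, so they are Euclidean. By Proposition 4.1, $Z$ is smooth and its cone is Ricci-flat. Thus $Z$ is one or two points, a circle, $S^2$, $\mathbb{RP}^2$, or $S^3/\Gamma$. Proposition 4.2 handles the circle. We exclude a point and $\mathbb{RP}^2$ by cobordism, as in [CN].

Approximate the projection $\pi:X\to\mathbb R^l\times[0,\infty)$ by smooth maps $\pi_j$ from large balls of $M_j$ to $\mathbb R^{l+1}$. Near $\pi^{-1}(0,1)$, approximate the projection to $Z$ by smooth maps $\xi_j$ into $Z$. For generic $(a,t)$ near $(0,1)$, the manifold $\Sigma=\pi_j^{-1}(a,t)$ has trivial normal bundle and bounds the compact manifold $\pi_j^{-1}(\{a\}\times(-\infty,t])$.

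Cover $\pi^{-1}(0,1)$ by finitely many limit charts. The transition maps of the charts on $M_j$ converge uniformly to those on $X$, so they have the same orientation signs. In these charts, $(\pi_j,\xi_j)$ converges to the identity. It therefore has degree one mod $2$, and pulls $w_1(X)$ back to $w_1(M_j)$.

Hence $\xi_j:\Sigma\to Z$ has degree one mod $2$, and $w_1(\Sigma)=\xi_j^*w_1(Z)$. If $Z$ is a point, $\Sigma$ has odd cardinality. If $Z=\mathbb{RP}^2$, then $w_1^2[\Sigma]\ne0$. In either case $\Sigma$ cannot bound. ∎

## 5. Two estimates near cones

Analogues of the next two lemmas are proved in [CJN] using entropy. The first must be linear in the defect.

**Lemma 5.1.** *Rescale so that $s=1$. Let $b_y$ solve $\Delta b_y=2n$ on $B_{20}(y)$, with $b_y-d_y^2\in W_0^{1,2}$. Then $|\nabla b_y|\le C$ on $B_{10}(y)$, and*
$$\int_{B_5(y)}\Big(|b_y-d_y^2|+|\nabla^2b_y-2g|^2+\mathrm{Ric}^+(\nabla b_y,\nabla b_y)\Big)\le C\mathcal E(y,1).$$

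*Proof.* The function $f=b_y-d_y^2$ has Laplacian $\nu_y$. By (A3) and (2.3), $\int(|f|+|\nabla f|)\le C\mathcal E(y,1)$. The gradient bound follows from (A2). Since $|\nabla d_y^2|^2=4d_y^2$, on $B_{10}(y)$ we have
$$\big||\nabla b_y|^2-4b_y\big|\le C(|f|+|\nabla f|).$$
Integrate the identity
$$\tfrac12\Delta(|\nabla b_y|^2-4b_y)=|\nabla^2b_y-2g|^2+\mathrm{Ric}(\nabla b_y,\nabla b_y)$$
against a cutoff from (A1). The $\mathrm{Ric}_-$ error is controlled by (2.3). ∎

**Lemma 5.2.** *There are $\theta\in(0,1/4)$ and $C$ with the following property. Suppose a blow-up sequence converges to $X_\Gamma$, with base point on the axis, and harmonic maps $v_j:B_3\to\mathbb R^k$ converge to the projection. Then for large $j$, every harmonic $f$ on $B_1$ satisfies*
$$\mathcal B_\theta(f)\le\tfrac12\mathcal B_1(f)+C\sup_{B_1}|\nabla f|^2\,\mathcal B_1(v_j).$$

*Proof.* Write $f=a\cdot v_j+w$, where $\nabla w$ is $L^2(B_1)$-orthogonal to the gradients of the components of $v_j$. Then $|a|\le C\sup|\nabla f|$. Since $\mathcal B_r$ is a nonnegative quadratic form, it suffices to prove $\mathcal B_\theta(w)\le\frac18\mathcal B_1(w)$.

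Take any sequence of such functions, normalized by $\langle|\nabla w_j|^2\rangle_{B_1}=1$ and $w_j(x_j)=0$. A subsequential limit lifts to a $\Gamma$-invariant harmonic function $w$ on the unit ball of $\mathbb R^n$. Its first derivatives at $0$ vanish along the axis, by orthogonality and the mean value property. They vanish in the normal directions by $\Gamma$-invariance. So $|w(z)|\le C|z|^2$ near $0$.

For each fixed small $t$, (A2) and (A4) now give $\sup_{B_t}|\nabla w_j|\le Ct$ and $\mathcal B_t(w_j)\le Ct^2$ for large $j$. Taking $Ct\le1/2$ and applying the Poincaré inequality to $|\nabla w_j|$ on $B_1$ gives $\mathcal B_1(w_j)\ge c$. The constants do not depend on the sequence. Choose $\theta$ with $C\theta^2<c/8$. ∎

## 6. Counting singular balls

A *pair* is $P=(y,r)$ with $y\in B_2(o)$, $r\le1$ dyadic, and $\rho(y)\le r$. It is a *$\delta$-neck* if $r\le\delta$ and $(M,r^{-1}d,y)$ is $\delta$-close, in the pointed Gromov–Hausdorff sense, to some $(X_\Gamma,y')$ with $\zeta(y')\le1/c_0$.

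A *family* is a finite set of pairs in which distinct pairs of the same radius $r$ have centres at distance at least $r$. It is *$\delta$-sparse* if it contains no $\delta$-neck, or if all its radii are equal. Put
$$|\mathcal F|=\sum_{(y,r)\in\mathcal F}r^k,\qquad\mathcal F(x,s)=\{(y,r)\in\mathcal F:y\in B_s(x),\ r\le s\}.$$

**Proposition 6.1.** *For every $\delta>0$ there are $\eta,C>0$ with the following property. Let $R\le\eta^2$, and let $\mathcal F=\mathcal F(x,R)$ be a $\delta$-sparse family such that*
$$s^{2-n}\int_{B_s(y)}\Xi\le\eta\quad\text{for all }(y,r)\in\mathcal F\text{ and all dyadic }s\in[r,R/\eta]. \tag{6.1}$$
*Then $|\mathcal F|\le CR^k$.*

*Proof.* Let $\mathsf S(t)$ be the assertion for families that also satisfy $\Phi(y,R/\eta)\le t$ at every centre. It is vacuous for $t<0$, and $\Phi$ is bounded. So suppose, for a contradiction, that $t_*=\sup\{t:\mathsf S(t)\text{ holds}\}$ is finite.

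Let $\eta_j'$ be a constant for $\mathsf S(t_*-1/j)$. There is then $C_j$ such that, for a family as in the proposition with $\eta\le\eta_j'$, and any ball $B_s(z)$ with $s\le2R$,
$$\big|\{(y,r)\in\mathcal F(z,s):\ r\ge s/j\ \text{ or }\ \Phi(y,s/j)\le t_*-1/j\}\big|\le C_js^k. \tag{6.2}$$
Indeed, there are boundedly many pairs with $r>\eta_j's/j$. For the others, cover the centres by balls of radius $\eta'_js/j$ and apply $\mathsf S(t_*-1/j)$.

Since $\mathsf S(t_*+1/j)$ fails, there are families $\mathcal F_j$ satisfying its hypotheses, with $\eta_j=\min(\eta_j',1/(2j))$, for which
$$\Theta_j:=\sup_{z,\ s\le R_j}s^{-k}|\mathcal F_j(z,s)|\ge jC_j.$$
This supremum is finite. Restrict the family to a ball attaining at least half of it, and rescale that ball to $B_1(x_j)$. The hypotheses persist, and
$$|\mathcal F_j|\ge\Theta_j/2,\qquad|\mathcal F_j(z,s)|\le\Theta_js^k\quad\text{for all }z,s. \tag{6.3}$$
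Fix $\lambda=12^{-k}/8$. Call $(z,s)$, with $s\le2$, *dense* if $|\mathcal F_j(z,s)|\ge\lambda\Theta_js^k$. Put
$$\mu_{z,s}=\frac1{\Theta_js^k}\sum_{(y,r)\in\mathcal F_j(z,s)}r^k\delta_y .$$

*Step 1: dense balls.* Take any sequence of dense balls $(z_j,s_j)$ and rescale them to radius $1$. By (6.1), we obtain a Ricci-null limit $X$. The measures $\mu_{z_j,s_j}$ subconverge to a nonzero measure $\mu$. By (6.2) and (6.3), $\mu(B_t)\le t^k$ for every ball.

By (6.2), each point of $\operatorname{supp}\mu$ is a limit of centres $y_j$ with
$$t_*-1/j\le\Phi(y_j,s_j/j)\le\Phi(y_j,js_j)\le t_*+1/j .$$
Such a point is a cone vertex of $X$, with volume ratio $1-t_*$. The bound on $\mu$ forces the vertex set to have dimension at least $k$. Also $X\ne\mathbb R^n$, because $\rho_\infty$ is finite. By Proposition 4.3, $X=X_\Gamma$. Moreover, $\operatorname{supp}\mu$ lies in the axis and spans it affinely.

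Now take arbitrary $(y_j,r_j)\in\mathcal F_j(z_j,s_j)$. We claim that $r_j/s_j\to0$. If all radii are equal, this follows from (6.2). Otherwise, a positive limit would make $(y_j,r_j)$ a $\delta$-neck for large $j$, by (3.10), which is excluded. Since $\rho(y_j)\le r_j$, the points $y_j$ approach the axis. Thus, uniformly over dense balls $(z,s)$ and $(y,r)\in\mathcal F_j(z,s)$,
$$r/s=o(1),\qquad\Phi(y,20s)=t_*+o(1),\qquad\Phi(y,40s)=t_*+o(1). \tag{6.4}$$

*Step 2: decay on dense balls.* The ball $(x_j,1)$ is dense. Choose harmonic maps $u_j:B_{10}(x_j)\to\mathbb R^k$ converging to the projection, with $u_j(x_j)=0$. We claim there is $C_1$ such that, for large $j$ and every dense $(z,s)$,
$$\mathcal B_{\theta s}(u_j)\le\tfrac12\mathcal B_s(u_j)+C_1\bar{\mathcal E}(z,s),\qquad\bar{\mathcal E}(z,s):=\int\mathcal E(y,s)\,d\mu_{z,s}(y), \tag{6.5}$$
provided $z$ is the centre of a pair in $\mathcal F_j(z,s)$. Here the balls defining $\mathcal B$ are centred at $z$.

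If not, take a sequence of dense balls violating (6.5) with $C_1\to\infty$, and apply Step 1. Choose small neighbourhoods of $k+1$ affinely independent points of $\operatorname{supp}\mu$. By Chebyshev's inequality, they contain centres $y_0,\dots,y_k$ with $\mathcal E(y_i,s)\le C'\bar{\mathcal E}(z,s)$, where $C'$ is independent of $j$. These defects tend to zero by (6.4).

By Lemma 5.1, fixed affine combinations of the harmonic functions $b_{y_i}-b_{y_0}$ give maps $v_j$ converging to the projection, with $\mathcal B_1(v_j)\le C''\bar{\mathcal E}(z,s)$. Lemma 5.2 gives the contradiction.

*Step 3: stopping and summing.* Put $s_i=2\theta^i$. For $P=(y,r)\in\mathcal F_j$, the ball $(y,s_0)$ is dense. Let $s(P)$ be the first $s_i$ for which $(y,s_i)$ is not dense. By (6.4) and induction on $i$, for large $j$ this exists and $r\le s(P)$. Define
$$D(P)=\sum_{s_i>s(P)}\big(\mathcal E(y,s_i)+\bar{\mathcal E}(y,s_i)\big).$$

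For $P'=(y',r')$, let $I(P')$ be the set of $i$ such that $P'\in\mathcal F_j(z,s_i)$ for some dense $(z,s_i)$. The intervals $[20s_i,40s_i]$ are disjoint. So monotonicity and (6.4) give $\sum_{i\in I(P')}\mathcal E(y',s_i)=o(1)$, uniformly in $P'$. Interchanging sums and using (6.3),
$$\sum_Pr^kD(P)\le\sum_{P'}r'^k\sum_{i\in I(P')}\mathcal E(y',s_i)\Big(1+\frac{|\mathcal F_j(y',s_i)|}{\Theta_js_i^k}\Big)=o(1)|\mathcal F_j|.$$
Hence there is a subfamily of *good* pairs, of mass at least $\Theta_j/4$, on which $D(P)=o(1)$ uniformly.

*Step 4: nondegeneracy.* For a good pair with centre $y$, put
$$\beta_i=\mathcal B_{s_i}(u_j),\qquad A_i=s_i^{-n}\int_{B_{s_i}(y)}(G_{u_j}-I).$$
Both $\beta_0$ and $A_0$ are $o(1)$. Summing (6.5) gives $\sum_{s_i\ge s(P)}\beta_i=o(1)$. By (2.1), (2.3) and (3.1),
$$|A_{i+1}-A_i|\le C(\beta_i+\mathcal E(y,s_i)).$$
So $A_i=o(1)$ for all $s_i\ge s(P)$. The Poincaré inequality then gives $\langle|G_{u_j}-I|\rangle_{B_{s_i}(y)}=o(1)$, uniformly.

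Along any sequence of these balls with $s_i>s(P)$, the rescaled maps therefore subconverge to a harmonic map with orthonormal gradients on the unit ball of some $X_\Gamma$. Its lift to $\mathbb R^n$ is affine and $\Gamma$-invariant, so it is an isometry on the axis.

Let $P,P'$ be good, with centres satisfying $d(y,y')\ge\max(s(P),s(P'))$. Choose $i$ with $s_{i+1}\le d(y,y')<s_i$. Both pairs belong to $\mathcal F_j(y,s_i)$, so at this scale both centres approach the axis. Thus, for large $j$ and all such $P,P'$,
$$|u_j(y)-u_j(y')|\ge\tfrac12d(y,y'). \tag{6.6}$$

Select good pairs $P_m=(y_m,r_m)$ in order of decreasing $s(P)$, each time discarding the pairs with centre in $B_{s(P_m)}(y_m)$. Every good pair belongs to some $\mathcal F_j(y_m,s(P_m))$. By (6.6), the balls $B_{s(P_m)/4}(u_j(y_m))$ are disjoint subsets of $B_3(0)\subset\mathbb R^k$. Hence $\sum_m s(P_m)^k\le12^k$; when $k=0$, (6.6) says that only one pair is selected. The stopping balls are not dense, so
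$$\Theta_j/4\le\lambda\Theta_j\sum_ms(P_m)^k\le\Theta_j/8,$$
a contradiction. ∎

From now on put $E=1+\int_{B_2(o)}|\mathrm{Ric}|^p$. Since $|\mathrm{Ric}|\le C(S_++\mathrm{Ric}_-)$ and $q>p$,
$$E\le C\Big(1+\int_{B_2(o)}S_+^p\Big). \tag{6.7}$$

**Proposition 6.2.** *Let $\mathcal F$ be a family with centres in $B_{3/2}(o)$. If $p=2$, assume it is $\delta$-sparse. Then $\sum_{\mathcal F}r^{n-2p}\le C_\delta E$.*

*Proof.* First suppose that $\mathcal F=\mathcal F(x,R)$, with $R\le\eta^2$, and that (6.1) holds. Then $\sum r^{n-2p}\le CR^{n-2p}$. For $p=2$ this is Proposition 6.1. For $p<2$, apply that proposition to each radius separately and sum $R^kr^{4-2p}$ over dyadic $r\le R$.

In general, by covering and discarding boundedly many pairs, assume $\mathcal F=\mathcal F(x,\eta^2)$. The pairs satisfying (6.1) contribute at most $C$. To each other pair, assign the smallest dyadic $s\in[r,\eta]$ at which (6.1) fails. Let $Z_s$ be a maximal $s$-separated subset of the centres assigned to $s$.

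For $z\in Z_s$, the pairs assigned to $s$ with centre in $B_s(z)$ contribute at most $Cs^{n-2p}$. Indeed, boundedly many have $r>\eta s/2$, and the first paragraph applies to the rest on balls of radius $\eta s/2$.

On $B_s(z)$ we have $\rho\le2s$. For a small constant $c$, put
$$\Xi_s=|\mathrm{Ric}|\,1_{\{s^2|\mathrm{Ric}|\ge c\eta\}}+\rho^{2p-2}|\mathrm{Ric}|^p\,1_{\{\rho\le2s\}}.$$
The failure of (6.1) gives $\int_{B_s(z)}\Xi_s\ge\eta s^{n-2}/2$. Since $p>1$, summing two geometric series gives $\sum_ss^{2-2p}\Xi_s\le C_\eta|\mathrm{Ric}|^p$. By bounded overlap,
$$\sum_s\#Z_s\,s^{n-2p}\le C_\eta\int_{B_2(o)}|\mathrm{Ric}|^p.\qquad∎$$

**Proof of (1.2), and of (1.1) for $p<2$.** Take $\varepsilon_1<\varepsilon$. Since $\Phi\ge1-\mathcal V$, the set in (1.2) lies in $\{\rho\le r\}$. Enlarge $r$ to a dyadic number, and apply Proposition 6.2 to a maximal $r$-separated subset of $\{\rho\le r\}\cap B_1(o)$. With (6.7), this proves (1.2).

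For $p<2$, use such subsets of $B_{3/2}(o)$ at all dyadic radii together. This gives $\int_{B_{3/2}(o)}\rho^{-2p}\le CE$. Now (3.9) and (6.7) give (1.1). ∎

## 7. The endpoint $p=2$

For $p=2$, the integral of $\rho^{-4}$ diverges logarithmically along necks. We need an estimate there that is homogeneous in the curvature.

**Lemma 7.1.** *Consider a blow-up sequence with $\sup_{B_{100}}\Phi(\cdot,100)\to0$ and $\int_{B_2}|\mathrm{Ric}|^2\le1$. Suppose that $\beta_j>0$ and*
$$\|\mathrm{Rm}\|_{L^{3/2}(B_1)}\le\beta_j,\qquad\|\mathrm{Ric}\|_{L^{3/2}(B_1)}=o(\beta_j).$$
*Then $|\mathrm{Rm}|/\beta_j$ subconverges in $L^1(B_{1/2})$ to a $C$-Lipschitz function $w$. For some $\kappa=\kappa(n)>0$,*
$$\tfrac12\Delta w^2\ge(1+\kappa)|\nabla w|^2. \tag{7.1}$$

*Proof.* Take $\varepsilon_j$-charts $u$, with $\varepsilon_j\to0$. By (3.3), $\nabla^2u$ is bounded in $L^4(B_1)$. By interpolation, both $\nabla^2u$ and $G-I$ tend to $0$ in $L^3(B_1)$. In the coordinates $z=u$, with $dV=J\,dz$, put
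$$W_j^{abcd}=\beta_j^{-1}J\,\mathrm{Rm}(\nabla u^a,\nabla u^b,\nabla u^c,\nabla u^d).$$
Use the second Bianchi identity, the equation $\partial_f(JG^{ef})=0$, and Hölder's inequality. On $B_{7/8}(0)$ they give
$$\sum_{\text{cyclic in }e,a,b}\partial_eW_j^{abcd}=\partial A_j+A_j',\qquad\sum_aW_j^{abad}=A_j'',$$
where $A_j,A_j',A''_j\to0$ in $L^1(dz)$. Contracting and differentiating, the Euclidean Laplacian of $W_j$ is a sum of first and second derivatives of such errors.

Cut off the errors outside $B_{3/4}(0)$, and let $P_j$ be the Newtonian potential of the resulting sum. Then $P_j\to0$ in distributions. It also tends to $0$ in measure, by the Euclidean weak $(1,1)$ estimate. The functions $W_j-P_j$ are harmonic on $B_{3/4}(0)$ and bounded as distributions, so they subconverge smoothly to some $W$.

Thus $W$ is a trace-free algebraic curvature tensor with harmonic components, satisfying the second Bianchi identity. Also $|\mathrm{Rm}|/\beta_j\to w:=|W|$ in measure. The $L^{3/2}$ bound upgrades this to $L^1$ convergence. Fatou's lemma gives $\|W\|_{L^{3/2}}\le1$, and hence the Lipschitz bound.

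Finally, suppose $\xi\otimes A$, with $\xi\ne0$, has the symmetries of $\nabla W$. Then $\xi\wedge A=0$ and $\iota_\xi A=0$ in the first two indices, so $A=0$. By compactness of unit spheres, Kato's inequality improves to $|\nabla W|^2\ge(1+\kappa)|\nabla w|^2$. This is (7.1). ∎

**Lemma 7.2.** *Let $\Omega$ be an open flat region of a blow-up limit, and let $\beta_j>0$ be bounded. Suppose that, over every compact subset of $\Omega$, $\|\mathrm{Rm}\|_{L^2}\le\beta_j$ for large $j$ and $\|\mathrm{Ric}\|_{L^2}=o(\beta_j)$. Then $|\mathrm{Rm}|/\beta_j$ subconverges in $L^2_{loc}(\Omega)$ to a locally Lipschitz function $w$ satisfying (7.1).*

*Proof.* Lemma 7.1 gives convergence in $L^1_{loc}$. We upgrade it by the Fefferman–Stein sharp function method. Put $f=|\mathrm{Rm}|$. Fix a compact $K\subset\Omega$, and a small $s_0$ such that $\Phi(\cdot,100s_0)\to0$ on a fixed neighbourhood of $K$. All balls below are centred near $K$, with radii at most $s_0$.

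For dyadic $s$, call $(y,s)$ *heavy* if $\int_{B_{2s}(y)}|\mathrm{Ric}|^2>s^k$. Heavy radii tend to $0$ uniformly. Let $U_j$ be the union of the corresponding balls $B_{2s}(y)$. Take the largest heavy radius at each centre. The Vitali lemma gives disjoint balls $B_{2s_i}(y_i)$ among these such that the balls $B_{16s_i}(y_i)$ cover $U_j$. Since $(y_i,16s_i)$ is not heavy, (3.8) gives
$$\int_{U_j}f^2\le C\sum s_i^k\le C\sum\int_{B_{2s_i}(y_i)}|\mathrm{Ric}|^2=o(\beta_j^2). \tag{7.2}$$

Fix $\varepsilon>0$. For large $j$, every non-heavy $(y,s)$ satisfies, with $B=B_{c\varepsilon s}(y)$,
$$\big\langle|f-\langle f\rangle_B|\big\rangle_B\le\varepsilon\langle f^{3/2}\rangle^{2/3}_{B_s(y)}+C_\varepsilon\langle|\mathrm{Ric}|^{3/2}\rangle^{2/3}_{B_s(y)} .$$
Otherwise, a sequence of counterexamples with $C_\varepsilon\to\infty$ would contradict the Lipschitz bound in Lemma 7.1. For heavy $(y,s)$, the left side is at most $2\langle f1_{U_j}\rangle_B$.

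Use Christ's dyadic cubes [Ch]. The dyadic Fefferman–Stein inequality on a cube $Q$ states that
$$\int_Q|f-\langle f\rangle_Q|^2\le C\int_Q(f^\#)^2,\qquad f^\#(y)=\sup_{y\in Q'\subset Q}\big\langle|f-\langle f\rangle_{Q'}|\big\rangle_{Q'} .$$
Put $\mathcal Mf(y)=\sup_{s\le s_0}\langle|f|^{3/2}\rangle_{B_s(y)}^{2/3}$. This operator is bounded on $L^2$. On cubes of diameter much smaller than $\varepsilon s_0$, the preceding estimates give
$$f^\#\le C\varepsilon\mathcal Mf+C_\varepsilon\mathcal M(|\mathrm{Ric}|+f1_{U_j}).$$
Sum over the cubes of one such generation that meet $K$. By (7.2),
$$\limsup_j\beta_j^{-2}\sum_Q\int_Q|f-\langle f\rangle_Q|^2\le C\varepsilon^2 .$$
Since $w$ is Lipschitz and the convergence holds in $L^1$, the $L^2(K)$ distance from $f/\beta_j$ to $w$ has upper limit at most $C_K\varepsilon$. Let $\varepsilon\to0$. ∎

For a pair $P=(y,r)$ and a dyadic $\sigma<1$, define
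$$I_P=B_r(y)\cap\{\rho\ge\sigma r\},\qquad O_P=B_{3r}(y)\cap\{\rho>\sigma r/4\},\qquad m_P=\frac{\rho^2}{r^2}+\frac{\sigma^2r^2}{\rho^2}.$$

**Proposition 7.3.** *There is $C_0$, independent of $\sigma$, with the following property. For every $\sigma$ there are $\delta>0$ and $C_\sigma$ such that every $\delta$-neck $P$ satisfies*
$$\int_{I_P}|\mathrm{Rm}|^2\le C_0\int_{O_P}m_P|\mathrm{Rm}|^2+C_\sigma\int_{O_P}|\mathrm{Ric}|^2. \tag{7.3}$$

*Proof.* We first prove an inequality on $X_\Gamma$. Let $\chi$ be Lipschitz with compact support off the axis, and let $w$ satisfy (7.1) near that support. We claim that
$$\int\chi^2w^2\le C(n)\int\zeta^2|\nabla\chi|^2w^2. \tag{7.4}$$
Put
$$a=\|\chi w\|_2,\quad b=\|\chi\zeta\nabla w\|_2,\quad e=\|\zeta w\nabla\chi\|_2,\quad L=-\int\chi^2w\langle\nabla w,\nabla\zeta^2\rangle .$$
Then $L\le2ab$. Since $\Delta\zeta^2=8$, integration by parts gives $4a^2\le L+2ae$, so $2a\le b+e$. Testing (7.1) with $\chi^2\zeta^2$ gives $(1+\kappa)b^2\le L+2be$. Hence $(1+\kappa)b\le2a+2e\le b+3e$. So $b\le3e/\kappa$, and (7.4) follows.

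Fix $\sigma$. Suppose that (7.3) fails along a sequence with $\delta_j\to0$ and $C_\sigma=j$. Rescale $r$ to $1$, so that the sequence subconverges to some $X_\Gamma$. Put $\beta_j^2=\int_{O_P}|\mathrm{Rm}|^2>0$. Since $m_P\ge2\sigma$,
$$\int_{O_P}|\mathrm{Ric}|^2\le\beta_j^2/j,\qquad\int_{I_P}|\mathrm{Rm}|^2\ge2C_0\sigma\beta_j^2 .$$
By (3.9), the last integral is at most $C(\sigma)+C\beta_j^2/j$. So $\beta_j$ is bounded. Lemma 7.2 gives a strong $L^2_{loc}$ limit $w$ on $B_3\cap\{\rho_\infty>\sigma/4\}$.

Let $\chi$ be the product of two linear cutoffs. The first equals $1$ on $B_1$ and vanishes outside $B_2$. The second equals $1$ where $\rho_\infty\ge\sigma$ and vanishes where $\rho_\infty\le\sigma/2$. By (3.10), $\zeta^2|\nabla\chi|^2\le C(\rho_\infty^2+\sigma^2\rho_\infty^{-2})$, with $C$ independent of $\sigma$. By (7.4),
$$0<\limsup_j\beta_j^{-2}\int_{I_P}|\mathrm{Rm}|^2\le\int\chi^2w^2\le C'\liminf_j\beta_j^{-2}\int_{O_P}m_P|\mathrm{Rm}|^2 .$$
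Taking $C_0=2C'$ gives a contradiction. ∎

**Proof of (1.1) for $p=2$.** Let $B_R(x)\subset B_{3/2}(o)$ be a small ball. For each dyadic $r\le R$, choose a maximal $r$-separated subset of $B_R(x)\cap\{\rho\le r\}$. These pairs form a family $\mathcal F$. It is finite because $\rho$ has a positive minimum on compact sets.

Fix $\sigma$, and take $\delta$ from Proposition 7.3. For the pairs that are not $\delta$-necks, (3.9) gives
$$\int_{I_P}|\mathrm{Rm}|^2\le C_\sigma r^k+C\int_{O_P}|\mathrm{Ric}|^2 .$$
By Proposition 6.2, these pairs satisfy $\sum r^k\le C_\sigma E$. For the other pairs we use (7.3).

Now count multiplicities.

* A point of $B_R(x)$ with $\rho\le\sigma R$ lies in some $I_P$ for every dyadic $r\in[\rho,\rho/\sigma]$. So it is counted at least $\log_2(1/\sigma)$ times.
* A point lies in at most $C$ sets $O_P$ of each radius $r$, and only if $\sigma r/4<\rho\le4r$. Hence $\sum_P1_{O_P}\le C_\sigma$. Summing two geometric series gives $\sum_Pm_P1_{O_P}\le C$, **with $C$ independent of $\sigma$**.

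By (3.8), the part of $B_R(x)$ where $\rho>\sigma R$ contributes at most $C_\sigma E$. Summing over $\mathcal F$, we obtain
$$\log_2(1/\sigma)\int_{B_R(x)}|\mathrm{Rm}|^2\le C\int_{B_{4R}(x)}|\mathrm{Rm}|^2+C_\sigma E .$$

Choose $\sigma$ with $C/\log_2(1/\sigma)\le\varepsilon_*$. By Lemma 2.2, $\int|\mathrm{Rm}|^2\le CE$ on every ball of a fixed small radius centred in $B_1(o)$. A covering and (6.7) complete the proof of Theorem 1. ∎
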